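\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Non-liftable space curves]
{Smooth space curves which do not lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
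\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
In every positive characteristic, we construct a smooth connected curve in
$\PP^3$ which has no embedded lifting to characteristic zero. We also find
non-liftable rank two bundles on $\PP^3$, smooth surfaces in $\PP^4$ and smooth
threefolds in $\PP^5$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic question about an object of algebraic geometry in characteristic $p$ is
whether it is the reduction of an object in characteristic zero. Serre
\cite{serre61} showed that the answer can be negative for smooth projective
varieties. In contrast, smooth projective curves always lift, and so do
hypersurfaces, complete intersections, and arithmetically Cohen--Macaulay
subschemes of codimension two.

The first case which these results leave open is that of a smooth curve together
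with an embedding into $\PP^3$. Hartshorne's lifting problem asks whether such a
curve is always the reduction of a space curve in characteristic zero
(cf.\ \cite[\S 22]{hartshorne10} and \cite{EH99}). The closest earlier result
that we know is due to Vakil \cite{vakil06}. His theorem on Murphy's law yields
non-liftable smooth curves in a projective space whose dimension is not
prescribed, as well as smooth surfaces in $\PP^5$ and possibly singular surfaces
in $\PP^4$. Jelisiejew \cite{jelisiejew20} later found non-liftable finite
subschemes of $\mathbb A^{16}$. Neither construction gives curves in $\PP^3$.

In this paper we answer the lifting problem in the negative, for every prime
$p$. We allow arbitrary base rings, with any amount of ramification:

\begin{thm}\label{t-main}
Let $k$ be an algebraically closed field of characteristic $p>0$.

Then there exists a smooth connected curve $C\subset \PP^3_k$ with the following
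property. If $\Lambda$ is a noetherian local ring with residue field $k$ and $C$
is the closed fibre of a closed subscheme of $\PP^3_\Lambda$ which is flat over
$\Lambda$, then $p$ is nilpotent in $\Lambda$.
\end{thm}

\begin{cor}\label{c-hilb}
For every prime $p$, the Hilbert scheme of $\PP^3_{\Z}$ has an irreducible
component which lies over the point $(p)\in\Spec\Z$ and whose general point
corresponds to a smooth geometrically connected curve.
\end{cor}

Our curves are zero loci of sections of twists of a single vector bundle, and
the obstruction is already carried by this bundle. From now on, \emph{non-liftable}
has the meaning fixed in \S\ref{ss-notation}. For a subscheme it refers to
embedded liftings, and it implies the property stated in Theorem~\ref{t-main}
(cf.\ Lemma~\ref{l-nilpotent}).

\begin{thm}\label{t-bundle}
Let $k$ be an algebraically closed field of positive characteristic.

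Then there exists a non-liftable vector bundle of rank two on $\PP^3_k$.
\end{thm}

The same bundle gives examples of codimension two in $\PP^n$ for $n\leq 5$. To
our knowledge, for $n\geq 6$ all the known smooth subvarieties of codimension
two are complete intersections, and these lift.

\begin{thm}\label{t-codim2}
Let $k$ be an algebraically closed field of positive characteristic and let
$n\in\{3,4,5\}$.

Then there exists a non-liftable smooth connected subvariety $X\subset\PP^n_k$
of codimension two.
\end{thm}

\subsection{Description of the proof}

It is classical that the incidences of the finite plane $\PP^2(\F_p)$ can only
be realised in characteristic $p$. Incidence configurations lie behind many
pathologies of deformation spaces (e.g.\ see \cite{vakil06,AZ17}). The
difficulty in $\PP^3$ is that a flat deformation of a union of lines need not be
a union of lines, since the nodes may be smoothed. We prevent this by placing
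suitable nilpotent structures on the lines. The argument has four parts.

\medskip

(I) We find two finite sets $\cA$ and $\cB$ of lines in $\PP^3_k$, each
consisting of pairwise disjoint lines, such that the incidences between $\cA$
and $\cB$ cannot be lifted (cf.\ Proposition~\ref{p-lines}). The mechanism is
that three common transversals force skew lines to lie in one ruling of a
quadric.

\medskip

(II) We construct a local complete intersection curve $Z$ which has multiplicity
four along the lines of $\cA$ and two along the lines of $\cB$, and which
satisfies $\omega_Z\simeq\MO_Z(-N)$ for a large $N$. We show that $Z$ is
non-liftable (cf.\ Theorem~\ref{t-Z}). Indeed, the negativity of $\omega_Z$
forces every component of a lifting to be non-reduced. Each quadruple line
contains a double line of very negative genus, and this prevents it from being a
limit of double curves. Hence the two multiplicities survive, and they keep
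adjacent lines from merging. Thus each line lifts. The incidences lift as well,
because the total space is Cohen--Macaulay. This contradicts (I).

\medskip

(III) The curve $Z$ is the zero scheme of a section of a rank two bundle $E$.
The Chern classes of $E$ force this section to extend to any lifting of $E$.
Thus $E$ is non-liftable (cf.\ Theorem~\ref{t-E}).

\medskip

(IV) For $m\gg0$, a general section of $E(m)$ vanishes along a smooth curve, and
a lifting of this curve would induce a lifting of $E$. A variant of this
argument applies in $\PP^4$ and $\PP^5$ (cf.\ Section~\ref{s-smooth}).

\begin{rem}
The main new point is the rigidity argument in (II). The doubling which produces
$Z$ is due to Ferrand \cite{ferrand75}, and double lines of arbitrarily negative
genus are well known (cf.\ \cite{migliore86}). Part (IV) uses Kleiman's method
for smoothing degeneracy loci \cite{kleiman69}, together with a comparison
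between deformations of sheaves and of curves of the kind studied by Kleppe
\cite{kleppe10}. We prove the statements that we need.
\end{rem}

\begin{rem}
Our proof tests liftings over discrete valuation rings. It therefore gives no
bound on the power of $p$ which vanishes in Theorem~\ref{t-main}, and we do not
claim that our curves fail to lift modulo $p^2$.
\end{rem}

\section{Preliminary results}

\subsection{Notation and conventions}\label{ss-notation}

\begin{itemize}
\item Throughout, $k$ is an algebraically closed field of characteristic $p>0$.
\item A \emph{curve} is a projective scheme over a field, of pure dimension one
and without embedded points. It may be reducible or non-reduced. Its dualising
sheaf is denoted by $\omega$.
\item A \emph{test ring} is a complete discrete valuation ring $R$ whose
fraction field $K$ has characteristic zero and whose residue field $\kappa$ is
algebraically closed, together with an embedding $k\subset\kappa$. We write
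$\pi$ for a uniformiser. The integral closure of $R$ in a finite extension of
$K$ is again a test ring, with the same residue field.
\item A \emph{lifting} over $R$ of a closed subscheme $X\subset\PP^n_k$ is an
$R$-flat closed subscheme $\cX\subset\PP^n_R$ such that $\cX_\kappa=X_\kappa$. A
\emph{lifting} over $R$ of a coherent sheaf $F$ on $\PP^n_k$ is an $R$-flat
coherent sheaf $\cF$ on $\PP^n_R$ such that $\cF_\kappa\simeq F_\kappa$. A
lifting of a vector bundle is locally free.
\item We call $X$ or $F$ \emph{non-liftable} if it has no lifting over any test
ring.
\item An \emph{$R$-line} is the linear subscheme of $\PP^3_R$ defined by a rank
two direct summand of $R^4$. The closure of a line of $\PP^3_K$ is an $R$-line.
Two $R$-lines with disjoint closed fibres are disjoint.
\item Chern classes on projective space are regarded as integers.
\end{itemize}

\subsection{Specialisation}

We first check that test rings detect all liftings.

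\begin{lemma}\label{l-nilpotent}
Let $X\subset\PP^n_k$ be non-liftable. Let $\Lambda$ be a noetherian local ring
and let $\cX\subset\PP^n_\Lambda$ be a $\Lambda$-flat closed subscheme. Assume
that $\cX_\Omega=X_\Omega$ for a common extension $\Omega$ of $k$ and of the
residue field of $\Lambda$.

Then $p$ is nilpotent in $\Lambda$.
\end{lemma}

\begin{proof}
Otherwise there is a prime ideal $\mathfrak q$ with $p\notin\mathfrak q$. The
local domain $\Lambda/\mathfrak q$ has characteristic zero and residue
characteristic $p$. It is dominated by a discrete valuation ring $R_0$ of its
fraction field \cite[Proposition 7.1.7]{egaii}. Choose an algebraically closed
field $\kappa$ containing $\Omega$ and the residue field of $R_0$, compatibly
with the residue field of $\Lambda$. By \cite[Theorem 29.1]{matsumura89} and
completion, $R_0$ is dominated by a complete discrete valuation ring $R$ with
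residue field $\kappa$. Then $\cX_R$ is a lifting of $X$, a contradiction.
\end{proof}

The same proof applies to coherent sheaves.

Let $R$ be a test ring and let $W\subset\PP^3_K$ be a curve. We denote by
$\overline W\subset\PP^3_R$ its scheme-theoretic closure, and by $W_0$ the
closed fibre of $\overline W$. Note that $W_0$ may have embedded points.

\begin{lemma}\label{l-special}
Let $W^1,\dots,W^r$ be the reduced irreducible components of $W$, and let $m_i$
be the length of $\MO_W$ at the generic point of $W^i$.

Then the following hold:
\begin{enumerate}
\item $W_0$ has the same Hilbert polynomial as $W$, and all its irreducible
components have dimension one.
\item $[W_0]=\sum_i m_i[W^i_0]$ as one-cycles.
\item Each $W^i_0$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $\overline W$ is flat over $R$, and $W_0$ is the Cartier divisor
defined by $\pi$. This gives (1). For (2), apply
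\cite[Lemma A.2.7]{fulton98} to the element $\pi$ in the local ring of
$\overline W$ at a generic point of $W_0$. Finally, $\overline{W^i}$ is
connected and proper over a complete local ring, so its closed fibre is
connected.
\end{proof}

\subsection{Basic results}

We use the following four classical theorems.

\begin{thm}[Hartshorne \cite{hartshorne62}]\label{t-connected}
The punctured spectrum of a noetherian local ring of depth at least two is
connected.
\end{thm}

\begin{thm}[Kleiman--Altman \cite{KA79}]\label{t-KA}
A reduced curve in $\PP^3_k$ which has embedding dimension at most two at every
point lies on a smooth surface of degree $s$ for every $s\gg0$.
\end{thm}

\begin{thm}[Serre correspondence, {\cite[\S\S 1--2]{hartshorne78}}]\label{t-serre}
Let $Z\subset\PP^3_k$ be a local complete intersection curve such that
$\omega_Z\simeq\MO_Z(c-4)$.

Then $Z$ is the zero scheme of a section $\sigma$ of a rank two vector bundle
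$E$ with $c_1(E)=c$ and $c_2(E)=\deg Z$, and there is an exact sequence
\[
0\to\MO\xrightarrow{\sigma}E\to I_Z(c)\to0.
\]
\end{thm}

\begin{thm}[Bogomolov's inequality, cf.\ {\cite[Theorem 7.3.1]{HL10}}]
\label{t-bogomolov}
Let $G$ be a rank two vector bundle on $\PP^3$ over an algebraically closed
field of characteristic zero. Assume that $c_1(G)^2>4c_2(G)$.

Then $G$ is not slope semistable. Equivalently, $H^0(G(j))\neq0$ for some
integer $j$ such that $c_1(G)+2j<0$.
\end{thm}

\section{A configuration of lines}\label{s-lines}

In this section we carry out (I). We start from the following form of von
Staudt's construction of addition.

\begin{lemma}\label{l-staudt}
Let $R$ be a local ring of residue characteristic $p$. For each
$P\in\PP^2(\F_p)$, let $\widetilde P\in\PP^2(R)$ be a point which reduces to
$P$. Assume that $\det(\widetilde P,\widetilde P',\widetilde P'')=0$ whenever
$P,P',P''$ are collinear.

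Then $p=0$ in $R$.
\end{lemma}

\begin{proof}
After a change of coordinates which reduces to the identity, the lifts of
\[
(1:0:0),\quad(0:1:0),\quad(0:0:1),\quad(1:1:1)
\]
are the $R$-points with the same coordinates. Suppose that $P$ is the
intersection of two distinct lines, each spanned by two points whose lifts are
known. Then $\widetilde P$ satisfies two known linear equations which are
independent over the residue field, and they determine $\widetilde P$.

The lines $x=y$ and $z=0$ show in this way that $(1:1:0)$ lifts to $(1:1:0)$.
Let $i\geq0$ be an integer such that $(i:0:1)$ lifts to $(i:0:1)$. Intersect the
line through $(i:0:1)$ and $(1:1:0)$ with the line through $(1:1:1)$ and
$(1:0:0)$. We find that $(i+1:1:1)$ lifts to $(i+1:1:1)$. Next, intersect the
line through $(i+1:1:1)$ and $(0:1:0)$ with the line through $(0:0:1)$ and
$(1:0:0)$. We find that $(i+1:0:1)$ lifts to $(i+1:0:1)$.

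By induction, the $R$-points $(p:0:1)$ and $(0:0:1)$ are both the chosen lift of
the same point of $\PP^2(\F_p)$. Thus $p=0$ in $R$.
\end{proof}

\begin{prop}\label{p-lines}
There exist finite sets $\cA$ and $\cB$ of lines in $\PP^3_k$, with no line in
common, which satisfy the following properties:
\begin{enumerate}
\item The lines of $\cA$ are pairwise disjoint, and so are the lines of $\cB$.
\item Over no test ring $R$ can one lift every $\ell\in\cA\cup\cB$ to an
$R$-line $\widetilde\ell$ in such a way that $\widetilde\ell_K$ meets
$\widetilde\ell'_K$ whenever $\ell$ meets $\ell'$.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct the lines. Choose a general $g\in\GL_3(k)$. For
$P\in\PP^2(\F_p)$ we may then write $gP=(\alpha_P:\beta_P:1)$, where
$\alpha_P\neq\alpha_Q$ and $\beta_P\neq\beta_Q$ if $P\neq Q$. Put
$M_P:=\diag(\alpha_P,\beta_P)$, so that $M_P-M_Q$ is invertible if $P\neq Q$.
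Write vectors of $k^4$ as pairs $(u,v)$ with $u,v\in k^2$, and define
\[
\ell_\infty:=\{u=0\},\qquad \ell_P:=\{v=M_Pu\}.
\]
These lines are pairwise disjoint. Let $\cA$ be the set of all of them.

Let $\lambda$ be a line of $\PP^2(\F_p)$. Fix distinct points $P,Q\in\lambda$
and put $T:=M_Q-M_P$. The map
\[
\PP^1\times\PP^1\to\PP^3,\qquad
([u],[t_0:t_1])\mapsto(t_0u,\ t_0M_Pu+t_1Tu)
\]
is an isomorphism onto a smooth quadric $\Sigma_\lambda$. For every
$P'\in\lambda$ we have $M_{P'}\in M_P+kT$. Hence $\ell_\infty$ and the lines
$\ell_{P'}$ with $P'\in\lambda$ belong to one ruling of $\Sigma_\lambda$. We
call the members of the other ruling \emph{$\lambda$-transversals}. Each of them
meets $\ell_\infty$ in exactly one point, and therefore does not belong to
$\cA$.

Let $\ell$ be any line which meets $\ell_\infty$ in exactly one point. Then
$\ell$ is either a $\lambda$-transversal or is not contained in
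$\Sigma_\lambda$. In both cases it meets only finitely many
$\lambda$-transversals. Choosing lines one at a time, we can thus find three
$\lambda$-transversals for each $\lambda$ so that all the chosen lines are
pairwise disjoint. Let $\cB$ be the set of these lines. Then (1) holds.

We now prove (2). Assume that such $R$-lines exist. After a change of
coordinates which reduces to the identity, we have
$\widetilde\ell_\infty=\{u=0\}$. Then
$\widetilde\ell_P=\{v=\widetilde M_Pu\}$ for a matrix $\widetilde M_P$ over $R$
which reduces to $M_P$. Let $P,P',P''$ be distinct points of a line $\lambda$,
and consider the matrix
\[
U:=(\widetilde M_{P'}-\widetilde M_P)^{-1}(\widetilde M_{P''}-\widetilde M_P),
\]
which has entries in $R$.

Let $\ell\in\cB$ be one of the three lines chosen for $\lambda$. As
$\widetilde\ell_K$ meets the generic fibres of $\widetilde\ell_\infty$ and
$\widetilde\ell_P$, it is spanned by $(0,w)$ and $(u,\widetilde M_Pu)$ for some
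non-zero $u,w\in K^2$. It also meets the generic fibres of $\widetilde\ell_{P'}$
and $\widetilde\ell_{P''}$. Hence
\[
(\widetilde M_{P'}-\widetilde M_P)u\qquad\text{and}\qquad
(\widetilde M_{P''}-\widetilde M_P)u
\]
are non-zero multiples of $w$, and $u$ is an eigenvector of $U$. The three
choices of $\ell$ give disjoint $R$-lines, so they give three distinct points
$[u]\in\PP^1(K)$. A $2\times2$ matrix with three distinct eigenlines is scalar.
Therefore
\[
\widetilde M_{P''}-\widetilde M_P=t\,(\widetilde M_{P'}-\widetilde M_P)
\qquad\text{for some }t\in R.
\]

Let $\widetilde\alpha_P$ and $\widetilde\beta_P$ be the diagonal entries of
$\widetilde M_P$, and let $\widetilde g\in\GL_3(R)$ be a lift of $g$. We have
shown that the points
$\widetilde P:=\widetilde g^{-1}(\widetilde\alpha_P:\widetilde\beta_P:1)$
satisfy the assumptions of Lemma~\ref{l-staudt}. Hence $p=0$ in $R$, which is
absurd.
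\end{proof}

\section{A non-liftable multiple structure}\label{s-multiple}

This section contains (II). We fix $\cA$ and $\cB$ as in
Proposition~\ref{p-lines}. Only the two properties stated there will be used.
Let $a:=\#\cA$ and $b:=\#\cB$, and let $\nu$ be the number of pairs
$(\ell,\ell')\in\cA\times\cB$ such that $\ell$ meets $\ell'$.

\subsection{Construction}

At most two of our lines pass through any given point, so their union has only
nodes as singularities. By Theorem~\ref{t-KA}, it lies on a smooth surface
$S\subset\PP^3_k$ of degree
\begin{equation}\label{e-s}
s>2a+b+2\nu.
\end{equation}
For a subset $\cA'\subset\cA$, consider the effective Cartier divisor
\[
D(\cA'):=2\sum_{\ell\in\cA'}\ell+\sum_{\ell\in\cB}\ell
\]
on $S$, and put $D:=D(\cA)$. These are local complete intersection curves in
$\PP^3_k$.

\begin{lemma}\label{l-chi}
If $\cA'\neq\emptyset$, then $\chi(\MO_{D(\cA')})>2a+b$.
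\end{lemma}

\begin{proof}
Let $D':=D(\cA')$ and $a':=\#\cA'$, and let $\nu'\leq\nu$ be the number of
incident pairs in $\cA'\times\cB$. A line $\ell\subset S$ satisfies
$K_S\cdot\ell=s-4$ and $\ell^2=2-s$. Hence
\[
D'^2=(4a'+b)(2-s)+4\nu',\qquad K_S\cdot D'=(2a'+b)(s-4).
\]
By adjunction,
\[
\chi(\MO_{D'})=-\tfrac12\,D'\cdot(D'+K_S)=sa'+b-2\nu'\geq s-2\nu.
\]
We conclude by (\ref{e-s}).
\end{proof}

We now apply Ferrand's doubling \cite{ferrand75} to $D$.

\begin{prop}\label{p-ferrand}
For every $N\gg0$, there exists a local complete intersection curve
$Z\subset\PP^3_k$ which satisfies the following properties:
\begin{enumerate}
\item $D\subset Z$ and $[Z]=2[D]=4\sum_{\ell\in\cA}\ell+2\sum_{\ell\in\cB}\ell$.
\item Near the generic point of each $\ell\in\cA$, the curve $Z$ lies on a
smooth surface.
\item $\omega_Z\simeq\MO_Z(-N)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L:=\omega_D(N)$, where $N$ is so large that $H^1(D,L)=0$ and the rank two
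bundle $\mathcal Hom(I_D/I_D^2,L)$ on $D$ is globally generated. Since
$\dim D=1$, a general section of this bundle vanishes nowhere. It defines a
surjection
\[
\rho\colon I_D\to L.
\]
Let $Z$ be the subscheme whose ideal is the kernel of $\rho$. Locally we can
write $I_D=(f,h)$, where $\rho(f)=0$ and $\rho(h)$ generates $L$. Then
$I_Z=(f,h^2)$, so $Z$ is a local complete intersection curve. The exact sequence
\begin{equation}\label{e-double}
0\to L\to\MO_Z\to\MO_D\to0
\end{equation}
gives (1).

For each $\ell\in\cA$, fix a closed point of $\ell$ which lies on no line of
$\cB$. Near this point we have $I_S=(x)$, $I_\ell=(x,y)$ and $I_D=(x,y^2)$,
where $x,y$ are part of a regular system of parameters. By global generation and
the generality of $\rho$, we may assume that $\rho(y^2)$ generates $L$ at each
of these finitely many points. We can then take $h=y^2$ and $f=x-\gamma y^2$ for
a local function $\gamma$. The surface $f=0$ is smooth at the chosen point, so
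(2) holds.

Applying $\mathcal Ext^2(-,\omega_{\PP^3})$ to (\ref{e-double}) and twisting by
$N$, we obtain
\[
0\to L\to\omega_Z(N)\to\MO_D\to0.
\]
As $H^1(D,L)=0$, the section $1$ of $\MO_D$ lifts to a section of the invertible
sheaf $\omega_Z(N)$. This section vanishes nowhere, since its image generates
$\MO_D$. This proves (3).
\end{proof}

For the rest of the paper, we put $\delta:=4a+2b$ and we fix such a curve $Z$,
with
\begin{equation}\label{e-N}
N>\delta+5.
\end{equation}
Note that $\deg Z=\delta$, which does not depend on $N$.

\subsection{Rigidity of the lines}

\begin{thm}\label{t-Z}
The curve $Z\subset\PP^3_k$ is non-liftable.
\end{thm}

\begin{proof}
Assume that $\cZ\subset\PP^3_R$ is a lifting over a test ring $R$. The
conclusions of Lemma~\ref{l-chi} and Proposition~\ref{p-ferrand} remain valid
over $\kappa$, and we omit this base change from the notation.

Since $\cZ$ is flat and proper over $R$, it is a local complete intersection. In
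particular, $\cZ$ is Cohen--Macaulay and $\omega_{\cZ/R}$ is an invertible sheaf
which restricts to the dualising sheaves of the two fibres. Moreover, $\cZ$ is
the closure of the curve $\cZ_K$.

After a finite extension of $K$, we may assume that the reduced irreducible
components $W^1,\dots,W^r$ of $\cZ_K$ are geometrically integral. Let $m_i$ be
the multiplicity of $\cZ_K$ along $W^i$, and write
\[
[W^i_0]=\sum_{\ell\in\cA\cup\cB}\mu_{i\ell}\,\ell.
\]
By (2) of Lemma~\ref{l-special},
\begin{equation}\label{e-mult}
\sum_im_i\mu_{i\ell}=
\begin{cases}
4&\text{if }\ell\in\cA,\\
2&\text{if }\ell\in\cB.
\end{cases}
\end{equation}
We reach a contradiction in four steps.

\setcounter{step}{0}
\begin{step}\label{s-mult}
We have $m_i\in\{2,4\}$ for every $i$.
\end{step}

\begin{proof}[Proof of Step~\ref{s-mult}]
Suppose that $m_i=1$, and put $W:=W^i$. The composite map
\[
\omega_W=\mathcal Hom(\MO_W,\omega_{\cZ_K})\hookrightarrow\omega_{\cZ_K}
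\to\omega_{\cZ_K}|_W
\]
is an isomorphism at the generic point of $W$. As $\omega_W$ is torsion free, it
is injective with cokernel of finite length. Hence
\[
-\chi(\MO_W)=\chi(\omega_W)\leq\chi(\omega_{\cZ_K}|_W).
\]
The sheaf $\omega_{\cZ/R}|_{\overline W}$ is flat over $R$, and its restriction
to $W_0$ is $\MO_{W_0}(-N)$. Therefore
\[
\chi(\omega_{\cZ_K}|_W)=\chi(\MO_{W_0}(-N))=\chi(\MO_W)-N\deg W.
\]
It follows that $N\deg W\leq2\chi(\MO_W)\leq2$, which contradicts (\ref{e-N}).

Thus $m_i\geq2$ for all $i$. Each $i$ contributes to (\ref{e-mult}) for at least
one line, so $m_i\leq4$. If $m_i=3$, then (\ref{e-mult}) would require another
component of multiplicity one, and we have just excluded this.
\end{proof}

\begin{step}\label{s-nosplit}
If $m_i=2$, then $\mu_{i\ell}=0$ for every $\ell\in\cA$.
\end{step}

\begin{proof}[Proof of Step~\ref{s-nosplit}]
Let $Y\subset\cZ_K$ be the reduced union of all the $W^i$ such that $m_i=2$.
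Then $Y_0$ is a closed subscheme of $Z$. By Step~\ref{s-mult} and
(\ref{e-mult}), every line of $\cB$ has coefficient one in $[Y_0]$, and every
line of $\cA$ has coefficient zero or two. Thus $[Y_0]=[D(\cA')]$ for a subset
$\cA'\subset\cA$. We have to show that $\cA'$ is empty.

Let $\eta$ be the generic point of a line of $\cA'$. By (2) of
Proposition~\ref{p-ferrand}, the ring $\MO_{Z,\eta}$ is a quotient of a discrete
valuation ring, so it has only one quotient of length two. Hence
$\MO_{Y_0,\eta}=\MO_{D,\eta}$. At the generic point of a line of $\cB$, both
$Y_0$ and $D$ are reduced. Therefore the subschemes $Y_0$ and $D(\cA')$ agree
outside a finite set. As $D(\cA')$ has no embedded points, it is a closed
subscheme of $Y_0$ defined by an ideal of finite length. We obtain
\[
\chi(\MO_{D(\cA')})\leq\chi(\MO_{Y_0})=\chi(\MO_Y)\leq h^0(\MO_Y).
\]
The curve $Y$ is reduced and its components are geometrically integral. Hence
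$h^0(\MO_Y)$ is at most the number of these components, which is at most
$\deg Y\leq2a+b$. Lemma~\ref{l-chi} now implies that $\cA'=\emptyset$.
\end{proof}

\begin{step}\label{s-lineslift}
Each $\overline{W^i}$ is an $R$-line, and $i\mapsto W^i_0$ is a bijection from
$\{1,\dots,r\}$ to $\cA\cup\cB$.
\end{step}

\begin{proof}[Proof of Step~\ref{s-lineslift}]
If $m_i=4$, then (\ref{e-mult}) shows that $[W^i_0]$ is a sum of distinct lines
of $\cA$. If $m_i=2$, then (\ref{e-mult}) and Step~\ref{s-nosplit} show that it
is a sum of distinct lines of $\cB$. In both cases these lines are pairwise
disjoint. By Lemma~\ref{l-special}, their union is the support of $W^i_0$ and is
connected. Thus $[W^i_0]$ is a single line and $\deg W^i=1$, so $W^i$ is a line.
By (\ref{e-mult}), every line of $\cA\cup\cB$ arises from exactly one index $i$.
\end{proof}

For $\ell\in\cA\cup\cB$, let $\widetilde\ell$ be the corresponding $R$-line.
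These are the irreducible components of $\cZ$.

\begin{step}\label{s-incidence}
If $\ell\in\cA$ meets $\ell'\in\cB$, then $\widetilde\ell_K$ meets
$\widetilde\ell'_K$.
\end{step}

\begin{proof}[Proof of Step~\ref{s-incidence}]
Let $z$ be the point $\ell\cap\ell'$. No other line of $\cA\cup\cB$ contains
$z$. Hence $\Spec\MO_{\cZ,z}$ has exactly two irreducible components, given by
$\widetilde\ell$ and $\widetilde\ell'$. The ring $\MO_{\cZ,z}$ is
Cohen--Macaulay of dimension two. By Theorem~\ref{t-connected}, the two
components have a common point other than $z$. This point cannot lie in the
closed fibre, so it lies in the generic fibre.
\end{proof}

Steps~\ref{s-lineslift} and \ref{s-incidence} contradict (2) of
Proposition~\ref{p-lines}, and the theorem is proved.
\end{proof}

\section{A non-liftable bundle of rank two}\label{s-bundle}

We turn to (III). Put $e:=N-4$, so that $e>\delta+1$ by (\ref{e-N}). By
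Theorem~\ref{t-serre}, the curve $Z$ is the zero scheme of a section $\sigma$ of
a rank two vector bundle $E$ on $\PP^3_k$ such that
\[
c_1(E)=-e,\qquad c_2(E)=\delta.
\]
Since $H^0(I_Z(-e))=0$, the space $H^0(E)$ is spanned by $\sigma$.

\begin{thm}\label{t-E}
The vector bundle $E$ is non-liftable.
\end{thm}

\begin{proof}
Assume that $\cE$ is a lifting over a test ring $R$, and let $G$ be its
geometric generic fibre. Then $G$ has the same Chern classes as $E$. Let $j$ be
the least integer such that $H^0(G(j))\neq0$. We have
$e^2>(\delta+1)^2\geq4\delta$, so Theorem~\ref{t-bogomolov} gives $j<e/2$.

By the minimality of $j$, a non-zero section of $G(j)$ does not vanish along a
divisor. Its zero scheme is thus empty or a curve, and
\[
0\leq c_2(G(j))=\delta-j(e-j).
\]
If $1\leq j<e/2$, then $j(e-j)\geq e-1>\delta$, which is impossible. Hence
$j\leq0$ and $H^0(G)\neq0$.

By flat base change, the finitely generated $R$-module $H^0(\cE)$ is non-zero.
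Choose $\widetilde\sigma\in H^0(\cE)$ which is not divisible by $\pi$. Its
restriction to the closed fibre is non-zero, so it is a non-zero scalar multiple
of $\sigma$. Let $\cZ$ be the zero scheme of $\widetilde\sigma$. Then
$\cZ_\kappa=Z_\kappa$. At a point of $Z_\kappa$, the two local components
$f_1,f_2$ of $\widetilde\sigma$ are such that $\pi,f_1,f_2$ is a regular
sequence. Hence $f_1,f_2,\pi$ is a regular sequence, and $\cZ$ is flat over $R$.
This contradicts Theorem~\ref{t-Z}.
\end{proof}

\section{From sheaves to smooth subvarieties}\label{s-smooth}

In this section we establish (IV). We begin with two operations on sheaves which
preserve non-liftability.

\begin{lemma}\label{l-transfer}
Let $n\geq3$ and let $F$ be a non-liftable coherent sheaf on $\PP^n_k$. Let $m$
be an integer such that $H^{n-2}(F(m-n-1))=0$, and let $V$ be a finite direct
sum of copies of $\MO(-m)$. Assume that a coherent sheaf $G$ fits into one of
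the following exact sequences:
\begin{enumerate}
\item $0\to V\to F\to G\to0$.
\item $0\to G\to V\to F\to0$.
\end{enumerate}

Then $G$ is non-liftable.
\end{lemma}

Since $n-2>0$, the condition on $m$ holds for all $m\gg0$ by Serre vanishing.

\begin{proof}
Assume that $\cG$ is a lifting of $G$ over a test ring $R$. We extend scalars to
$\kappa$, and we let $\cV$ be the direct sum of line bundles on $\PP^n_R$ which
lifts $V$. Since $\cG$ is flat over $R$, we have
$\Ext^i_{\PP^n_R}(\cG,V)=\Ext^i(G,V)$. Thus there are exact sequences
\begin{multline*}
\Ext^i(\cG,\cV)\to\Ext^i(G,V)\to\Ext^{i+1}(\cG,\cV)\\
\xrightarrow{\ \pi\ }\Ext^{i+1}(\cG,\cV)\to\Ext^{i+1}(G,V)
\end{multline*}
of finitely generated $R$-modules. By Nakayama's lemma, the first map is
surjective whenever $\Ext^{i+1}(G,V)=0$. Note also that $\Ext^1(V,V)=0$, and
that $\Ext^2(F,V)=0$ by Serre duality and the assumption on $m$.

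In case (1), these two vanishings give $\Ext^2(G,V)=0$. Hence the given
extension is the reduction of an extension $0\to\cV\to\cF\to\cG\to0$. The sheaf
$\cF$ is a lifting of $F$, a contradiction.

In case (2), they give $\Ext^1(G,V)=0$. Hence the inclusion $G\to V$ is the
reduction of a map $\varphi\colon\cG\to\cV$. Suppose that local sections satisfy
$\pi v=\varphi(w)$. As $G\to V$ is injective, we can write $w=\pi w'$ locally,
and then $v=\varphi(w')$. Thus the cokernel of $\varphi$ has no $\pi$-torsion.
It is a lifting of $F$, again a contradiction.
\end{proof}

\begin{prop}\label{p-smooth}
Let $n\in\{3,4,5\}$ and let $F$ be a non-liftable vector bundle of rank $r$ on
$\PP^n_k$.

Then, for every $m\gg0$, there is an exact sequence
\[
0\to\MO(-m)^{\oplus(r-1)}\to F\to I_X(c)\to0,\qquad c:=c_1(F)+(r-1)m,
\]
where $X\subset\PP^n_k$ is a non-liftable smooth connected subvariety of
codimension two.
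\end{prop}

\begin{proof}
Direct sums of line bundles lift. Hence $F$ is not such a sum, and in particular
$r\geq2$. Take $m$ so large that $F(m-1)$ is globally generated and
\[
H^{n-2}(F(m-n-1))=0,\qquad H^1(F(-c))=0.
\]
For every closed point $x$, the first of these conditions implies that
\[
H^0(F(m))\to F(m)\otimes\MO/\mathfrak m_x^2
\]
is surjective. Thus maps $\varphi\colon\MO(-m)^{\oplus(r-1)}\to F$ realise all
first order jets at $x$.

In the space of $r\times(r-1)$ matrices, those of rank exactly $r-2$ form a
smooth locally closed subvariety $\Delta$ of codimension two. Those of smaller
rank form a subset which is empty or of codimension six. The jets at $x$ whose
value lies in $\Delta$ and which are not transverse to $\Delta$ have codimension
$2+(n-1)=n+1$. Both $6$ and $n+1$ exceed $n$. By a dimension count, a general
$\varphi$ has rank at least $r-2$ everywhere and is transverse to $\Delta$. Its
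degeneracy scheme $X$ is then empty or smooth of pure codimension two.

By the Hilbert--Burch theorem, $\varphi$ is injective with cokernel $I_X(c)$. If
$X$ were empty, the resulting sequence would split and $F$ would be a sum of
line bundles. So $X\neq\emptyset$. Moreover $H^1(I_X)\simeq H^1(F(-c))=0$, and
thus $X$ is connected.

The ideal sheaf of a lifting of $X$ is a lifting of $I_X$. By (1) of
Lemma~\ref{l-transfer}, the sheaf $I_X(c)$ is non-liftable. Hence so is $X$.
\end{proof}

\begin{prop}\label{p-higher}
For every $n\geq3$, there exists a non-liftable vector bundle on $\PP^n_k$.
\end{prop}

\begin{proof}
By Theorem~\ref{t-E}, we may assume that $n\geq4$. Let
$\iota\colon\PP^3_k\to\PP^n_k$ be the inclusion of the subspace
$x_4=\dots=x_n=0$. We claim that $\iota_*E$ is non-liftable.

Let $\cF$ be a lifting over $R$. By properness, the support of $\cF$ is disjoint
from the subspace $x_0=\dots=x_3=0$ of $\PP^n_R$. The projection from this
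subspace is an affine morphism to $\PP^3_R$, so it is finite on the support of
$\cF$. The direct image of $\cF$ is therefore coherent and flat over $R$, and
its closed fibre is $E_\kappa$. This contradicts Theorem~\ref{t-E} and proves
the claim.

Put $F_0:=\iota_*E$. Given $F_i$, choose $m_i\gg0$ and let $F_{i+1}$ be the
kernel of a surjection onto $F_i$ from a direct sum of copies of $\MO(-m_i)$. By
(2) of Lemma~\ref{l-transfer}, every $F_i$ is non-liftable. As $\PP^n_k$ is
regular of dimension $n$, the sheaf $F_n$ is locally free.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t-bundle}]
This is Theorem~\ref{t-E}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-codim2}]
Apply Proposition~\ref{p-smooth} to the vector bundle given by
Proposition~\ref{p-higher}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Combine the case $n=3$ of Theorem~\ref{t-codim2} with Lemma~\ref{l-nilpotent}.
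\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-hilb}]
Let $C$ be a non-liftable smooth connected curve in $\PP^3$ over
$\overline{\F}_p$, and let $x$ be the corresponding point of the Hilbert scheme
$H$ of $\PP^3_\Z$. Lemma~\ref{l-nilpotent}, applied to the universal family over
$\MO_{H,x}$, shows that $p$ is nilpotent in this ring. Thus every irreducible
component of $H$ through $x$ lies over $(p)$. The smooth geometrically connected
curves form an open subset of $H$ containing $x$, and the result follows.
\end{proof}

\section{Examples}

\subsection{The curves defined by $E$}

We record the invariants of our space curves, and a consequence for linear
series.

\begin{ex}\label{ex-invariants}
Apply Proposition~\ref{p-smooth} to the bundle $E$ of Section~\ref{s-bundle}.
For every $m\gg0$, we obtain a non-liftable smooth connected curve
$C_m\subset\PP^3_k$, which is the zero scheme of a section of $E(m)$. Hence
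\[
\deg C_m=m^2-em+\delta,\qquad\omega_{C_m}\simeq\MO_{C_m}(2m-e-4).
\]
Thus the curve in Theorem~\ref{t-main} can be taken to be subcanonical, and for
each $p$ there are infinitely many components as in Corollary~\ref{c-hilb}.
\end{ex}

\begin{ex}\label{ex-series}
Let $C:=C_m$ with $m\gg0$, and let $L:=\MO_C(1)$. For $i=0,1$ we have
\[
H^i(I_C(1))\simeq H^i(E(e-m+1))=0,
\]
so $h^0(L)=4$. The pair $(C,L)$ lifts to characteristic zero, because the
obstructions lie in second cohomology groups on a curve. However, every lifting
$(\mathcal C,\mathcal L)$ of this pair over a test ring satisfies
$h^0(\mathcal L_K)\leq3$. Otherwise all the sections of $L$ would extend to
$\mathcal L$. They would define a morphism $\mathcal C\to\PP^3_R$ which is a
closed immersion on the closed fibre, and hence a closed immersion. Its image
would be a lifting of $C\subset\PP^3_k$.
\end{ex}

\subsection{The projective plane}

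The dimension of the ambient space in Theorems~\ref{t-main} and \ref{t-bundle}
cannot be lowered.

\begin{ex}
A plane curve is lifted by lifting its equation. If $F$ is a vector bundle on
$\PP^2_k$, then the graded module $\bigoplus_jH^0(F(j))$ has depth at least two,
and so projective dimension at most one. Thus $F$ is the cokernel of an
injective map between direct sums of line bundles. Lift the matrix of this map
to any test ring. As in the proof of Lemma~\ref{l-transfer}, the cokernel is a
lifting of $F$.
\end{ex}

\end{document}
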